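# Dominant-Strategy Gains from Trade via Online Contention Resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-sided markets in which each seller owns one item and each buyer has independent values for the items, additive subject to a down-closed constraint. For one buyer and $m$ items, Cai, Goldner, Ma and Zhao gave a dominant-strategy mechanism that approximates the gains from trade within $O(\log^2 m)$, and within $O(\log m)$ for matroid and similar constraints. We obtain a constant fraction of the first-best gains from trade, for any number of buyers with arbitrary down-closed constraints. The mechanism is a lottery over two deterministic dominant-strategy mechanisms. It is individually rational ex post and runs no deficit in expectation.

Our main tool is a reduction that turns greedy online contention resolution schemes into budget balanced posted price mechanisms. For matroid constraints it recovers $1/8$ of the first best with one buyer and $2/27$ with many. It also handles matroid constraints on the market as a whole.

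## 1 Introduction

The gains from trade of a market are the buyers' values minus the sellers' costs, summed over the trades that take place. Myerson and Satterthwaite [18] showed that the largest possible gains, called the *first best*, are in general incompatible with incentives, voluntary participation and a balanced budget. For agents with one private number, the size of the loss is now well understood. Deng et al. [11] recovered a constant fraction of the first best in bilateral trade. Babaioff et al. [2] did so in matching markets, with a dominant-strategy mechanism. The best possible fraction is $1/2$ in both settings [3, 15, 16].

Less is known when a buyer has a separate private value for each item. This setting was introduced by Cai, Goldner, Ma and Zhao [6], who considered $m$ single-item sellers and one buyer who is additive subject to a down-closed constraint. They gave a dominant-strategy $O(\log^2 m)$-approximation to the best Bayesian mechanism. The factor improves to $O(\log m)$ if the constraint admits a greedy *online contention resolution scheme* (OCRS), a notion due to Feldman, Svensson and Zenklusen [12]. For a single unit-demand buyer, a reduction in [6] combined with [2] gives a constant.

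Very recently, Bergemann et al. [5] proved that half of the first best is attainable in much more general multi-dimensional markets. Their mechanism, whose existence follows from duality, is Bayesian: truthfulness and participation are guaranteed only on average over the other agents' types. To our knowledge, it has remained open whether a constant is possible with dominant strategies, even for one buyer with a matroid constraint. We show that it is, for every down-closed constraint and any number of buyers.

The case of one buyer with a matroid constraint shows both the difficulty and our way around it. Suppose that each seller reports a cost, and that the item is then offered at a price that increases with this report. Call an item *active* if the buyer values it at its price or more. A greedy OCRS supplies a smaller family of feasible sets in which every active item is bought with constant probability, whatever else the buyer prefers.

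This preserves a constant fraction of the gains, but it does not preserve budget balance. Truthfulness can force the mechanism to lose money on sellers with low costs and to recover it on sellers with high costs. The budget is thus a sum of terms of both signs, and knowing each term up to a constant factor says nothing about the sign of the sum.

We therefore apply the OCRS to a different objective, namely the gains plus $\lambda$ times the budget surplus. For every $\lambda\ge0$ there are prices under which each active item contributes a nonnegative amount to this objective. A lower bound on selection probabilities is then all that we need. Exact budget balance is restored at the very end, by mixing two mechanisms.

### 1.1 Markets and greedy OCRSs

A market has $n$ buyers and $m$ sellers, and seller $k$ owns item $k$. A *trade* is a pair $e=(i,k)$ of a buyer and an item. Whenever $e$ appears together with $i$ or $k$, these denote its buyer and its item. Let $N$ be the set of trades and $N_i$ the set of trades of buyer $i$.

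Buyer $i$ has a private value $b_e\ge0$ for each $e\in N_i$, and seller $k$ has a private cost $s_k\ge 0$. All these variables are independent and have known distributions. We assume finite supports; Appendix A treats arbitrary bounded distributions. Utilities are additive over trades and quasi-linear in money.

Each buyer has a public down-closed family $\mathcal F_i\subseteq 2^{N_i}$. In addition, there may be $r\ge0$ *market-wide* matroids on $N$. A set $T\subseteq N$ is *feasible* if it uses each item at most once, satisfies $T\cap N_i\in\mathcal F_i$ for all $i$, and is independent in every market-wide matroid. Let $\mathcal F$ be the family of feasible sets. We discard trades that are infeasible on their own. The first best is
$$\mathrm{FB}=\mathbb E\Big[\max_{T\in\mathcal F}\sum_{e\in T}(b_e-s_k)\Big].$$

A deterministic mechanism is *truthful* if, whatever the others report, every agent maximizes its utility by reporting the truth, and this utility is nonnegative. For a mechanism $\mathcal M$, let $\mathrm{GFT}(\mathcal M)$ be its expected gains from trade. Let $\mathrm{Sur}(\mathcal M)$ be the expected amount paid by the buyers minus the expected amount paid to the sellers. As in [2], we call a possibly randomized mechanism *budget balanced* if $\mathrm{Sur}(\mathcal M)\ge0$.

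**Definition 1.1** (selectability [12]). An element $e$ is *selectable* for a set $A$ and a nonempty down-closed family $\mathcal G$ if $I\cup\{e\}\in\mathcal G$ for all $I\subseteq A$ with $I\in\mathcal G$.

The family $\mathcal F_i$ has a *$(\delta,\eta)$-selectable greedy OCRS* if for every $z\in\delta\cdot\operatorname{conv}\{\mathbf 1_I: I\in\mathcal F_i\}$ there is a random down-closed $\mathcal G_i\subseteq\mathcal F_i$ with the following property. If $A$ contains each $e$ independently with probability $z_e$, then each element is selectable for $A$ and $\mathcal G_i$ with probability at least $\eta$.

By [12], one can take $\eta=1-\delta$ for matroids, $\eta=\exp(-2\delta)$ for matchings, and $\eta=\frac{1-2\delta}{2-2\delta}$ for knapsacks if $\delta\le1/2$. When constraints are intersected, their values of $\eta$ multiply.

**Definition 1.2** (posted price mechanism). A *posted price mechanism* consists of a down-closed family $\mathcal G\subseteq\mathcal F$ and, for each trade, a price $p_e\in[0,\infty]$ that is a nondecreasing function of the report $s_k$.

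The buyers arrive in a fixed order. If $T$ is the set of trades made so far, buyer $i$ buys a set $J\subseteq N_i$ with $T\cup J\in\mathcal G$ that maximizes $\sum_{e\in J}(b_e-p_e)$. Ties go to larger sets, and then follow a fixed order. The seller of a sold item receives her *threshold*, which is the highest report at which the item would still be sold.

### 1.2 Our results

Our first result converts greedy OCRSs into mechanisms.

**Theorem 1.3.** *Let $\delta\in(0,1)$, and suppose that every $\mathcal F_i$ has a $(\delta,\eta)$-selectable greedy OCRS. Let $\kappa=\eta(1-\delta)^{r}$ if $n=1$, and $\kappa=\eta(1-\delta)^{r+1}$ otherwise. For every order of the buyers there is a budget balanced lottery over two truthful posted price mechanisms whose gains from trade are at least $\frac{\delta\kappa}{2}\mathrm{FB}$.*

For one buyer and $r=0$, this is a $\delta\eta/2$ fraction of the first best. The corresponding guarantee in [6] is an $\Omega(\delta\eta/\log m)$ fraction of the best Bayesian mechanism. That paper already uses greedy OCRSs, but with prices that ignore the sellers' reports, and it shows that such prices cannot give a constant. It also introduces prices that depend on the reports, but then allows the buyer only one item. Theorem 1.3 combines the two features.

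Taking $\delta=1/2$ and $\delta=1/(r+3)$ gives the following bounds.

**Corollary 1.4.** *If every $\mathcal F_i$ is a matroid, the lottery of Theorem 1.3 obtains*

- *$\mathrm{FB}/8$ for one buyer and $r=0$;*
- *$2\,\mathrm{FB}/27$ for any number of buyers and $r=0$;*
- *$\mathrm{FB}/(2\mathrm e(r+3))$ in general.*

General down-closed families have no OCRS with constant parameters. For them we use the reduction only for trades with unusually high values. The remaining trades are covered by VCG mechanisms, with and without entry fees.

**Theorem 1.5.** *Let $r=0$, and let $\mathcal F_1,\dots,\mathcal F_n$ be arbitrary down-closed families. There is a budget balanced lottery over two truthful mechanisms whose gains from trade are at least $\mathrm{FB}/560$.*

The case $n=1$ is the model of [6], where Theorem 1.5 replaces $O(\log^2m)$ by a constant.

No fraction above $1/2$ is possible [15], and we have not optimized our constants. For a single unit-demand buyer, the constant of [2] is better than ours. The Bayesian result of [5] also covers correlated values and sellers with several items, which we do not. We make no claim about the time needed to compute our lotteries.

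## 2 From Budget Balance to Virtual Gains

In this section we replace the budget constraint by a multiplier and derive the benchmark used in both theorems. The use of such a multiplier goes back to [18]. We assume $\mathrm{FB}>0$, since otherwise there is nothing to prove. For $\lambda\ge0$, let
$$L_\lambda(\mathcal M)=\mathrm{GFT}(\mathcal M)+\lambda\cdot\mathrm{Sur}(\mathcal M).$$

**Lemma 2.1.** *Let $\mathcal C$ be a class of mechanisms that contains one with positive surplus. Suppose that for every $\lambda\ge0$ some $\mathcal M\in\mathcal C$ has $L_\lambda(\mathcal M)\ge g$. Then for every $g'<g$ there is a budget balanced lottery over two members of $\mathcal C$ with gains at least $g'$. If $\mathcal C$ is finite, this also holds for $g'=g$.*

*Proof.* Let $K$ be the convex hull of the points $(\mathrm{GFT}(\mathcal M),\mathrm{Sur}(\mathcal M))$ for $\mathcal M\in\mathcal C$. Suppose that $K$ misses $[g',\infty)\times[0,\infty)$. A separating line gives $\alpha,\beta\ge0$, not both zero, such that $\alpha\,\mathrm{GFT}+\beta\,\mathrm{Sur}\le\alpha g'$ on $\mathcal C$. The mechanism with positive surplus forces $\alpha>0$. Then $\lambda=\beta/\alpha$ contradicts the hypothesis.

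Hence some lottery over finitely many members is budget balanced and has gains at least $g'$. Maximizing the gains over budget balanced lotteries on these members is a linear program with two constraints besides nonnegativity. It therefore has an optimum supported on at most two members. If $\mathcal C$ is finite, the same program over all of $\mathcal C$ has value at least $g'$ for every $g'<g$. ∎

A posted price mechanism with positive surplus always exists. Since $\mathrm{FB}>0$, for some trade the largest possible $b_e$ exceeds the smallest possible $s_k$. Offer only this trade, at that value, and only when the seller reports that cost.

From now on, $\lambda\ge0$ is fixed.

### 2.1 Virtual values and virtual costs

We use Myerson's ironing [17]. Write $b_e=B_e(u_e)$ and $s_k=S_k(q_k)$, where the quantiles $u_e,q_k$ are independent and uniform on $(0,1]$. Here $B_e$ is a nonincreasing and $S_k$ a nondecreasing left-continuous step function. Define
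$$R_e(u)=\int_0^uB_e+\lambda uB_e(u),\qquad C_k(q)=\int_0^qS_k+\lambda qS_k(q),$$
with $R_e(0)=C_k(0)=0$. Let $\bar R_e$ be the least concave majorant of $R_e$, and $\bar C_k$ the greatest convex minorant of $C_k$. Their left derivatives are the *virtual value* $\varphi_e(u)$ and the *virtual cost* $\psi_k(q)$.

On each step of $B_e$ the function $R_e$ is affine, and between steps it can only jump down. Likewise, $C_k$ is affine on steps and can only jump up. So the envelopes are piecewise linear. Their *vertices*, among which we count $0$ and $1$, are endpoints of steps, and at a vertex the envelope equals the original curve. In particular, $\psi_k=\psi_k(q_k)$ is a nondecreasing function of $s_k$.

**Observation 2.2.** *For all $u\in(0,1]$ we have $\varphi_e(u)\le(1+\lambda)B_e(u)$.*

*Proof.* Let $w$ be the smallest vertex with $w\ge u$. Since $R_e\le\bar R_e$ with equality at $w$, the left derivative of $\bar R_e$ at $w$ is at most that of $R_e$. Thus $\varphi_e(u)=\varphi_e(w)\le(1+\lambda)B_e(w)\le(1+\lambda)B_e(u)$. ∎

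Call a mechanism *monotone* if a sold item remains sold when its seller lowers her report. A monotone mechanism that pays thresholds is truthful for the sellers, because each seller in effect faces a price that does not depend on her report.

**Lemma 2.3.** *Let $\mathcal M$ be a deterministic monotone mechanism that pays thresholds. Suppose that its set of trades $T$ depends on the costs only through the virtual costs. If $P$ is the total payment of the buyers, then*
$$L_\lambda(\mathcal M)=\mathbb E\Big[\sum_{e\in T}(b_e-\psi_k)+\lambda P\Big].$$

*Proof.* Fix all variables except $q_k$. Item $k$ is sold exactly when $q_k$ lies in some interval $(0,q]$. This interval is a union of level sets of $\psi_k$, so $q$ is a vertex of $\bar C_k$. If $q>0$, the threshold is $S_k(q)$. The expected cost of seller $k$ plus $\lambda$ times her expected payment is therefore
$$C_k(q)=\bar C_k(q)=\mathbb E\big[\psi_k\cdot\mathbf 1[k\text{ is sold}]\big].$$
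Take expectations over the other variables and sum over $k$. ∎

### 2.2 The benchmark

Let $Z_e=\varphi_e(u_e)-\psi_k(q_k)$ be the *virtual gain* of $e$, and let
$$V=\mathbb E\Big[\max_{T\in\mathcal F}\sum_{e\in T}Z_e\Big].$$
Whenever we maximize over $\mathcal F$, we take the first maximizer in a fixed order of $\mathcal F$. This has the following immediate consequence.

**Observation 2.4.** *If the weights of some feasible sets, including the maximizer, rise by a common amount and the other weights do not change, then the maximizer does not change.*

The next bound concerns the market in which every trade has its own buyer. It is a dual form of the $1/2$ theorem for matching markets [3, 16], and the idea of contracting quantiles at random appears in [3]; see also [5]. We include a proof for completeness.

**Lemma 2.5.** *$V\ge\mathrm{FB}/2$.*

*Proof.* Let $O$ be the first-best set, and fix $\alpha,\beta\in(0,1]$. Independently mark each trade with probability $\alpha$ and each item with probability $\beta$. Give a marked trade the new quantile $\alpha u_e$, and an unmarked trade a fresh uniform quantile in $(\alpha,1]$. Treat the items in the same way, using $\beta$. The new quantiles are again independent and uniform. The marked trades of $O$ whose items are marked form a feasible set, so
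$$\mathbb E\Big[\sum_{e\in O}\big(\varphi_e(\alpha u_e)-\psi_k(\beta q_k)\big)\Big]\le\frac{V}{\alpha\beta}.\tag{1}$$

Let $\rho=\lambda/(1+\lambda)$. We set $\alpha=t^\rho$ and $\beta=(1-t)^\rho$, and integrate (1) over $t\in(0,1)$. Since
$$\frac1{\alpha\beta}=\Big(\frac1t+\frac1{1-t}\Big)^\rho\le t^{-\rho}+(1-t)^{-\rho},$$
the right side integrates to at most $2(1+\lambda)V$. It remains to show that the left side integrates to at least $(1+\lambda)\mathrm{FB}$.

Let $\Phi_e(u)=\int_0^1\varphi_e(t^\rho u)\,dt$. For every $w\in(0,1]$,
$$\int_0^w\Phi_e=\int_0^1t^{-\rho}\bar R_e(t^\rho w)\,dt\ge\int_0^1t^{-\rho}R_e(t^\rho w)\,dt=(1+\lambda)\int_0^wB_e.$$
The last equality holds because the absolutely continuous function $t\mapsto(1+\lambda)t^{1-\rho}\int_0^{t^\rho w}B_e$ has derivative $t^{-\rho}R_e(t^\rho w)$ almost everywhere.

By Observation 2.4, the step function $u\mapsto\Pr[e\in O\mid u_e=u]$ is nonincreasing. It is thus a nonnegative combination of indicators of intervals $(0,w]$, and so
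$$\mathbb E\big[\Phi_e(u_e)\mathbf 1[e\in O]\big]\ge(1+\lambda)\,\mathbb E\big[b_e\mathbf 1[e\in O]\big].$$

Now let $\Psi_k(q)=\int_0^1\psi_k((1-t)^\rho q)\,dt$. The same calculation with $\bar C_k\le C_k$ gives $\int_0^w\Psi_k\le(1+\lambda)\int_0^wS_k$. The probability that $O$ uses item $k$ is nonincreasing in $q_k$, so
$$\mathbb E\big[\Psi_k(q_k)\mathbf 1[O\text{ uses }k]\big]\le(1+\lambda)\,\mathbb E\big[s_k\mathbf 1[O\text{ uses }k]\big].$$
Summing over trades and items completes the proof. ∎

## 3 Constructing Posted Price Mechanisms

In this section we prove Theorem 1.3. We first check incentives.

**Observation 3.1.** *Every posted price mechanism is monotone and truthful.*

*Proof.* Each buyer gets a best option from a menu that does not depend on her report and contains the empty set. For monotonicity, suppose that item $k$ is unsold, and raise the report of seller $k$. Options that contain $k$ become weakly worse, and the other options are unaffected. By induction along the order, every buyer makes the same choice as before. So $k$ remains unsold. ∎

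The main step is the following proposition.

**Proposition 3.2.** *Under the assumptions of Theorem 1.3, there is a posted price mechanism $\mathcal M$ with $L_\lambda(\mathcal M)\ge\delta\kappa V$ in which every finite price $p_e$ lies in the support of $b_e$.*

There are only finitely many posted price mechanisms with such prices. Hence Theorem 1.3 follows from Proposition 3.2 together with Lemmas 2.1 and 2.5. The rest of the section proves the proposition.

### 3.1 The prices

Let $T^*$ be the maximizer in the definition of $V$, and let $a_e=\Pr[e\in T^*\mid s_k]$. This is a function of $\psi_k$, and it is nonincreasing by Observation 2.4. Since $T^*$ uses each item at most once, $\sum_i a_{(i,k)}\le1$ for every value of $s_k$.

We choose a random price that is accepted with probability $\delta a_e$. Let $0=w_0<w_1<\dots$ be the vertices of $\bar R_e$, and let $\xi_e$ be an independent uniform variable on $(0,1]$. If $a_e=0$, let $\omega_e=0$. If $\delta a_e\in(w_{j-1},w_j]$, let
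$$\omega_e=\begin{cases}w_j&\text{if }\xi_e\le\dfrac{\delta a_e-w_{j-1}}{w_j-w_{j-1}},\\[1ex] w_{j-1}&\text{otherwise.}\end{cases}$$
Set $p_e=B_e(\omega_e)$, or $p_e=\infty$ if $\omega_e=0$.

The quantile $\omega_e$ is nonincreasing in both $q_k$ and $\xi_e$. So for fixed $\xi_e$ the price is a nondecreasing function of $\psi_k$, and hence of $s_k$.

Call $e$ *active* if $b_e\ge p_e$, or equivalently if $u_e\le\omega_e$. Let $A$ be the set of active trades. Then
$$\Pr[e\in A\mid s_k]=\delta a_e,\qquad z_e:=\Pr[e\in A]=\delta\Pr[e\in T^*].\tag{2}$$
By Lemma 2.3, an executed trade contributes $g_e=b_e+\lambda p_e-\psi_k$ to $L_\lambda$.

**Lemma 3.3.** *Every active trade has $g_e\ge0$. Moreover, $\mathbb E[\sum_{e\in A}g_e]\ge\delta V$.*

*Proof.* Condition on $s_k$. If $e$ is active, then $\omega_e=w_j$ for some $j\ge1$, and this requires $a_e>w_{j-1}$. So some realization with this value of $s_k$ has $e\in T^*$ and a quantile $u>w_{j-1}$ for $e$. Trades of $T^*$ have nonnegative virtual gain because $\mathcal F$ is down-closed. With Observation 2.2 we get
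$$\psi_k\le\varphi_e(u)\le\varphi_e(w_j)\le(1+\lambda)p_e.$$
Since $b_e\ge p_e$, it follows that $g_e\ge0$.

For the second claim, recall that $\bar R_e$ is affine between vertices, is concave, and vanishes at $0$. Therefore
$$\mathbb E\big[g_e\mathbf 1[e\in A]\mid s_k\big]=\mathbb E\big[R_e(\omega_e)-\psi_k\omega_e\mid s_k\big]=\bar R_e(\delta a_e)-\psi_k\delta a_e\ge\delta\big(\bar R_e(a_e)-\psi_ka_e\big).$$
As $\varphi_e$ is nonincreasing, its expectation over any event of probability $a_e$ is at most $\int_0^{a_e}\varphi_e=\bar R_e(a_e)$. So the last expression is at least $\delta\,\mathbb E[Z_e\mathbf 1[e\in T^*]\mid s_k]$. Take expectations and sum over $e$. ∎

### 3.2 Matroids with correlated active sets

The trades of one buyer are active independently of each other. The trades of one item are not, since they share a cost. For the market-wide matroids we thus cannot use the OCRS of [12] as a black box. Its chain decomposition, however, works for every distribution, as the next lemma shows. The construction and the counting argument are those of [12].

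**Lemma 3.4.** *Let $M$ be a matroid on $N$ and let $\delta\in(0,1)$. Let $A$ be any random subset of $N$ whose marginals satisfy $z(D)\le\delta\operatorname{rank}(D)$ for all $D\subseteq N$. Then there is a down-closed family $\mathcal H$ of independent sets such that every $e$ with $z_e>0$ is selectable for $A$ and $\mathcal H$ with probability at least $1-\delta$.*

*Proof.* Let $D_0=\{e:z_e>0\}$. Given a nonempty $D_j$, put $A_j=A\cap D_j$ and start with $D=\varnothing$. While some $e\in D_j\setminus D$ satisfies
$$\Pr\big[e\in\operatorname{span}((A_j\cup D)\setminus\{e\})\big]>\delta,$$
add it to $D$. Let $D_{j+1}$ be the final set $D$.

We claim that $D_{j+1}\ne D_j$. Otherwise, scan $D_j$ in the order of insertion and greedily pick a basis $f_1,\dots,f_h$. We have $h\ge1$ because $D_0$ has no loops. The elements inserted before $f_\ell$ are spanned by $f_1,\dots,f_{\ell-1}$. So the insertion rule gives
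$$\Pr\big[f_\ell\notin\operatorname{span}(A_j\cup\{f_1,\dots,f_{\ell-1}\})\big]<1-\delta.$$
Adding $f_1,\dots,f_h$ to $A_j$ one at a time raises its rank to $h$. Taking expectations yields the contradiction
$$h<\mathbb E[\operatorname{rank}(A_j)]+(1-\delta)h\le z(D_j)+(1-\delta)h\le h.$$

Hence the chain $D_0\supsetneq D_1\supsetneq\cdots$ ends with the empty set. Let $\mathcal H$ consist of the sets $I\subseteq D_0$ such that $I\cap(D_j\setminus D_{j+1})$ is independent in $(M|_{D_j})/D_{j+1}$ for every $j$. Such sets are independent in $M$. An element $e\in D_j\setminus D_{j+1}$ is selectable whenever it is not spanned by $(A_j\cup D_{j+1})\setminus\{e\}$. By the stopping rule, this happens with probability at least $1-\delta$. ∎

Lemma 3.4 does not condition on $e$ being active. We obtain a conditional guarantee by treating the trades of the same item separately.

### 3.3 Combining the constraints

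By (2), the vector $z/\delta$ is a convex combination of characteristic vectors of feasible sets. So we may apply the OCRS of each buyer to the restriction of $z$ to $N_i$, which gives a random family $\mathcal G_i$. We may also apply Lemma 3.4 to each market-wide matroid, which gives families $\mathcal H_1,\dots,\mathcal H_r$. Define
$$\mathcal G=\{T\in\mathcal F\;:\;T\cap N_i\in\mathcal G_i\text{ for all }i,\text{ and }T\in\mathcal H_t\text{ for all }t\}.$$

**Lemma 3.5.** *Let $z_e>0$. Conditioned on any values of $u_e$, $\xi_e$ and $q_k$, the trade $e$ is selectable for $A$ and $\mathcal G$ with probability at least $\kappa$.*

*Proof.* Let $A'$ be the set of active trades whose item is not $k$. Consider the following events.

- $E$: no trade of item $k$ other than $e$ is active.
- $E_0$: the trade $e$ is selectable for $A'\cap N_i$ and $\mathcal G_i$.
- $E_t$ for $1\le t\le r$: the trade $e$ is selectable for $A'$ and $\mathcal H_t$.

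If all of them occur, then $e$ is selectable for $A$ and $\mathcal G$.

By (2) and the union bound, $E$ has conditional probability at least $1-\delta$. If $n=1$, it always occurs. The event $E$ depends only on the variables of item $k$, and $E_0,\dots,E_r$ do not depend on these variables. It therefore suffices to show that $\Pr[E_0\cap\dots\cap E_r]\ge\eta(1-\delta)^r$.

Shrinking the active set preserves selectability. Since $A\cap N_i$ has a product distribution, $\Pr[E_0]\ge\eta$. By Lemma 3.4, $\Pr[E_t]\ge1-\delta$ for $t\ge1$.

We multiply these bounds as in [12]. The set $A'$ can only shrink when one of the independent variables $u_f,\xi_f,q_\ell$ grows. So for fixed $\mathcal G_i$, the events $E_0,\dots,E_r$ are increasing in these variables. By Harris's inequality [13], the probability of their intersection is at least the product of their probabilities. Only $E_0$ depends on $\mathcal G_i$, so averaging over $\mathcal G_i$ gives the bound. ∎

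*Proof of Proposition 3.2.* Draw the variables $\xi_e$ and the families $\mathcal G_i$, and run the resulting posted price mechanism. Let $T$ be its set of trades.

Buyers take only active trades, since $\mathcal G$ is down-closed. They take every active trade that is selectable for $A$ and $\mathcal G$: adding it keeps the set in $\mathcal G$ and does not lower the utility, and ties go to larger sets. By Lemmas 2.3, 3.3 and 3.5, the expected value of $L_\lambda$ is
$$\mathbb E\Big[\sum_{e\in T}g_e\Big]\ge\sum_e\mathbb E\big[g_e\mathbf 1[e\in A]\,\mathbf 1[e\text{ is selectable}]\big]\ge\kappa\,\mathbb E\Big[\sum_{e\in A}g_e\Big]\ge\delta\kappa V.$$
Some outcome of the draw attains at least this value. ∎

## 4 From Selectable to Arbitrary Constraints

In this section we prove Theorem 1.5, so $r=0$ throughout. The theorem follows from the next proposition.

**Proposition 4.1.** *There is a truthful mechanism $\mathcal M$ with $L_\lambda(\mathcal M)\ge V/279$.*

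Indeed, by Lemma 2.5 we may then apply Lemma 2.1 with $g=\mathrm{FB}/558$ and $g'=\mathrm{FB}/560$.

The proof splits the trades into heavy and light ones. Such core–tail decompositions come from revenue maximization [1, 14]. So do VCG mechanisms with entry fees [7, 20], median fees [8], and the combination of OCRSs with entry fees [9, 10]. A core–tail approach has also been used for gains from trade when one seller owns all items; see the account in [4, Section 1.3]. What we need in addition are entry fees that keep the allocation monotone for each of many sellers.

### 4.1 Three mechanisms

Let $V_1$ be the benchmark of the market in which every buyer may make at most one trade. The buyers' constraints in that market are matroids. So Proposition 3.2 with $\delta=1/3$ and $\eta=2/3$ gives a truthful mechanism $\mathcal M_0$ with
$$L_\lambda(\mathcal M_0)\ge\tfrac4{27}V_1.\tag{3}$$

For the other two mechanisms, let $c_k=\psi_k/(1+\lambda)$ and $v_e=b_e-c_k$. Let $T$ maximize $v(T)=\sum_{e\in T}v_e$ over $\mathcal F$, and put $W=v(T)$ and $T_i=T\cap N_i$. We associate two numbers with buyer $i$.

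- $W_{-i}$ is the largest weight of a feasible set disjoint from $N_i$.
- $\mu_i$ is the smallest median of $W$ when the values of buyer $i$ are redrawn and all other reports are fixed.

Neither number depends on the report of buyer $i$. Define
$$x_i=W_{-i}-v(T\setminus N_i),\qquad f_i=\mu_i-W_{-i}.$$
We have $x_i\ge0$ because $\mathcal F$ is down-closed, and $f_i\ge0$ because $W\ge W_{-i}$ always holds.

Mechanism $\mathcal M_1$ sets $\nu_i=W_{-i}$, and mechanism $\mathcal M_2$ sets $\nu_i=\mu_i$. In both, buyer $i$ is *served* if $W\ge\nu_i$. A served buyer makes the trades $T_i$ and pays
$$\sum_{e\in T_i}c_k+\pi_i,\qquad\text{where }\pi_i=\nu_i-v(T\setminus N_i).$$
The other buyers neither trade nor pay. Sellers of sold items receive their thresholds.

**Lemma 4.2.** *Both mechanisms are truthful, and*
$$L_\lambda(\mathcal M_1)\ge(1+\lambda)\sum_i\mathbb E[x_i],\qquad L_\lambda(\mathcal M_2)\ge\frac{1+\lambda}2\sum_i\mathbb E[f_i].$$

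*Proof.* Suppose that some report of buyer $i$ leads to the maximizer $T'$ and gets her served. Her true utility is then $v(T')-\nu_i\le W-\nu_i$, where $v$ and $W$ refer to her true values. Reporting the truth gives her $\max\{W-\nu_i,0\}$, which is optimal and nonnegative.

Next, suppose that item $k$ is sold to buyer $i$, and that its seller lowers her report. Then $c_k$ falls by some $\varepsilon\ge0$. By Observation 2.4, the set $T$ is unchanged and $W$ rises by exactly $\varepsilon$. For every profile of values, the weight of every feasible set rises by at most $\varepsilon$. So $W_{-i}$ and $\mu_i$ rise by at most $\varepsilon$, and buyer $i$ is still served. Thus both mechanisms are monotone.

By Lemma 2.3, a served buyer contributes $v(T_i)+\lambda\pi_i$ to $L_\lambda$. Being served means that $v(T_i)\ge\pi_i$, so her contribution is at least $(1+\lambda)\pi_i$. In $\mathcal M_1$ every buyer is served and $\pi_i=x_i$. In $\mathcal M_2$ we have $\pi_i=x_i+f_i\ge f_i$. The other agents' reports determine $f_i$, and given these reports, buyer $i$ is served with probability at least $1/2$. ∎

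### 4.2 Heavy trades

In this subsection and the next we condition on all costs. We write $\mathbb E_s$, $V(s)$ and $V_1(s)$ for the conditional quantities. The objects defined here serve only the analysis, so they may depend on the costs in any way.

Consider the program
$$\max_{y\in[0,1]^N}\ \sum_e\int_0^{y_e}\big(B_e(u)-c_k\big)\,du\qquad\text{s.t.}\qquad\sum_ky_{(i,k)}\le\tfrac14\ \ \forall i,\qquad\sum_iy_{(i,k)}\le\tfrac14\ \ \forall k.$$
Its objective is concave and piecewise linear. Let $y$ be an optimum, with optimal multipliers $\tau_i\ge0$ for the buyers and $\theta_k\ge0$ for the items. Put $\Delta=\sum_i\tau_i+\sum_k\theta_k$.

Call $e$ *heavy* if $u_e\le y_e$, and *light* otherwise. Let $H$ be the set of heavy trades. The optimality conditions give
$$v_e\ge\tau_i+\theta_k\ \text{ if $e$ is heavy},\qquad v_e\le\tau_i+\theta_k\ \text{ if $e$ is light},\qquad\sum_ey_e(\tau_i+\theta_k)=\frac\Delta4.\tag{4}$$
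Define
$$\mathrm{Heavy}=\mathbb E_s\Big[\sum_{e\in H}\max\{Z_e,0\}\Big],\qquad\mathrm{Light}=\mathbb E_s\Big[\max_{I\in\mathcal F,\ I\cap H=\varnothing}v(I)\Big].$$
Observation 2.2 gives $Z_e\le(1+\lambda)v_e$, and hence
$$V(s)\le\mathrm{Heavy}+(1+\lambda)\,\mathrm{Light}.\tag{5}$$

Trades are heavy independently. So the constraints of the program imply that, for every $i$ and $k$,
$$\Pr[\text{no trade of buyer $i$ or of item $k$ is heavy}]\ge\big(\tfrac34\big)^2=\tfrac9{16}.\tag{6}$$

**Lemma 4.3.** *$\frac{1+\lambda}4\Delta\le\mathrm{Heavy}\le\frac{16}9V_1(s)$.*

*Proof.* If $y_e>0$, then $\bar R_e(y_e)\ge R_e(y_e)\ge(1+\lambda)y_eB_e(y_e)$. Together with (4), this gives
$$\mathbb E_s\big[Z_e\mathbf 1[e\in H]\big]=\bar R_e(y_e)-\psi_ky_e\ge(1+\lambda)y_e(\tau_i+\theta_k).$$
Summing over $e$ proves the first inequality.

For the second, take the heavy trades with $Z_e>0$ that share neither their buyer nor their item with another heavy trade. They form a feasible set with at most one trade per buyer. The event that no other heavy trade shares the buyer or item of $e$ is independent of $u_e$. By (6), its probability is at least $9/16$. ∎

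### 4.3 Light trades

**Lemma 4.4.** *$\frac9{16}\,\mathrm{Light}\le3\Delta+2\sum_i\mathbb E_s[x_i+f_i]$.*

We first show that this lemma completes the proof.

*Proof of Proposition 4.1.* By (5) and Lemmas 4.3 and 4.4,
$$V(s)\le\Big(1+\frac{16}9\cdot12\Big)\mathrm{Heavy}+\frac{32}9(1+\lambda)\sum_i\mathbb E_s[x_i+f_i].$$
Let $L$ be the largest of $L_\lambda(\mathcal M_0)$, $L_\lambda(\mathcal M_1)$ and $L_\lambda(\mathcal M_2)$. By Lemma 4.3 and (3), the expectation of $\mathrm{Heavy}$ over the costs is at most $\frac{16}9\cdot\frac{27}4L=12L$. By Lemma 4.2, $(1+\lambda)\sum_i\mathbb E[x_i+f_i]\le3L$. Therefore
$$V\le\tfrac{67}3\cdot12L+\tfrac{32}3L\le279L.\qquad∎$$

The proof of Lemma 4.4 uses the convex distance inequality.

**Lemma 4.5** (Talagrand [19, Theorem 4.1.1]). *Let $X$ be a random vector with independent coordinates, and let $K$ be a set with $\Pr[X\in K]>0$. Define*
$$d(X)=\sup_{\alpha\ge0,\ \|\alpha\|_2=1}\ \min_{Y\in K}\ \sum_{k:\,X_k\ne Y_k}\alpha_k.$$
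*Then $\mathbb E[\exp(d(X)^2/4)]\le1/\Pr[X\in K]$.*

If $\Pr[X\in K]\ge1/2$, Jensen's inequality gives $\mathbb E[d(X)^2]\le4\ln2<3$.

*Proof of Lemma 4.4.* We bound the weight of the light trades of $T$, first from below and then from above.

Let $u'_e=u_e$ if $e$ is light, and draw $u'_e$ uniformly from $(y_e,1]$ otherwise. The vector $u'$ is independent of $H$. Let $O$ be the best feasible set for the weights $B_e(u'_e)-c_k$. Its expected weight is at least $\mathrm{Light}$, and each of its trades has nonnegative weight.

Let $O'$ consist of the trades of $O$ whose buyer and item belong to no heavy trade. These trades are light, so (6) gives $\mathbb E_s[v(O')]\ge\frac9{16}\mathrm{Light}$. The sets $O'$ and $T\cap H$ are feasible and have no buyer or item in common. Since $r=0$, their union is feasible. The optimality of $T$ now yields
$$\mathbb E_s[v(T\setminus H)]\ge\mathbb E_s[v(O')]\ge\tfrac9{16}\mathrm{Light}.\tag{7}$$

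For the upper bound, note that $v_e\ge0$ for $e\in T$, and let $\hat v_e=\min\{v_e,\tau_i\}$. By (4), a light trade has $v_e\le\theta_k+\hat v_e$. As $T$ uses each item at most once,
$$v(T\setminus H)\le\sum_k\theta_k+\sum_i\hat v(T_i).\tag{8}$$

Fix a buyer $i$ and the values of all other buyers. Let $X$ be her vector of values, and let $K$ be the set of her value vectors for which $W\le\mu_i$. Then $\Pr[X\in K]\ge1/2$.

Given $X$, put $\alpha_k=\hat v_{(i,k)}$ if $(i,k)\in T_i$, and $\alpha_k=0$ otherwise. Then $\|\alpha\|_2^2\le\tau_i\hat v(T_i)$. So some $Y\in K$ differs from $X$ on coordinates of total $\alpha$-weight at most
$$d(X)\sqrt{\tau_i\,\hat v(T_i)}\le\tfrac12\hat v(T_i)+\tfrac12\tau_id(X)^2.$$
Delete from $T$ the trades of buyer $i$ on which $X$ and $Y$ differ. What remains is feasible and has the same weight under $X$ and under $Y$. Since $Y\in K$,
$$\mu_i\ge v(T\setminus N_i)+\tfrac12\hat v(T_i)-\tfrac12\tau_id(X)^2.$$
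As $\mu_i-v(T\setminus N_i)=x_i+f_i$, this says that $\hat v(T_i)\le2(x_i+f_i)+\tau_id(X)^2$. By Lemma 4.5,
$$\mathbb E_s[\hat v(T_i)]\le2\,\mathbb E_s[x_i+f_i]+3\tau_i.$$
Combining this with (7) and (8) proves the lemma. ∎

## References

[1] M. Babaioff, N. Immorlica, B. Lucier and S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.

[2] M. Babaioff, A. Rubinstein, X. Tan and K. Wang. Approximating gains-from-trade in matching markets. arXiv:2604.00129, 2026.

[3] X. Bei, B. Li, W. Wu and S. Zhou. Second-best gains from trade in matching markets. arXiv:2609.18724, 2026.

[4] X. Bei, W. Wu and S. Zhou. The power of simple mechanisms: A tight $e$-approximation for gains from trade in matching markets. arXiv:2609.37997, 2026.

[5] D. Bergemann, Y. Cai, K. Wang, J. Wu and R. Xu. Second-best trade is half efficient in multidimensional markets. arXiv:2611.14489, 2026.

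[6] Y. Cai, K. Goldner, S. Ma and M. Zhao. On multi-dimensional gains from trade maximization. SODA 2021.

[7] Y. Cai, N. R. Devanur and S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.

[8] Y. Cai and M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.

[9] Y. Cai and M. Zhao. Simple mechanisms for profit maximization in multi-item auctions. EC 2019.

[10] S. Chawla and J. B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. EC 2016.

[11] Y. Deng, J. Mao, B. Sivan and K. Wang. Approximately efficient bilateral trade. STOC 2022.

[12] M. Feldman, O. Svensson and R. Zenklusen. Online contention resolution schemes. SODA 2016.

[13] T. E. Harris. A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56, 1960.

[14] X. Li and A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. *PNAS* 110, 2013.

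[15] Z. Liu, Y. Qin, Z. Ren and Z. Wang. Second-best bilateral trade is 1/2 efficient. arXiv:2606.03849, 2026.

[16] Z. Liu, Y. Qin and Z. Wang. From bilateral trade to matching markets: Sharp gains from trade. arXiv:2609.30702, 2026.

[17] R. B. Myerson. Optimal auction design. *Math. Oper. Res.* 6, 1981.

[18] R. B. Myerson and M. A. Satterthwaite. Efficient mechanisms for bilateral trading. *J. Econom. Theory* 29, 1983.

[19] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81, 1995.

[20] A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.

## A Distributions with Infinite Support

**Proposition A.1.** *Suppose that the values and costs have arbitrary bounded distributions. Then Theorem 1.5 holds as stated, and Theorem 1.3 holds with any factor smaller than $\delta\kappa/2$.*

*Proof.* Assume $\mathrm{FB}>0$. Then there are a trade $e$ and support points $\beta>\sigma$ with $\Pr[b_e\ge\beta]\Pr[s_k\le\sigma]>0$. Offering only $e$, at price $\beta$, whenever $s_k\le\sigma$ gives a positive surplus. For some finite $\lambda_0$, this mechanism has $L_\lambda\ge\mathrm{FB}$ for all $\lambda\ge\lambda_0$. Lemma 2.1 does not need finite supports, so it remains to consider $\lambda<\lambda_0$.

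Round the values down and the costs up to multiples of a small $\gamma>0$. This lowers the first best by at most $2\gamma m$. Compute the virtual values, the virtual costs, $V$, the prices and $\mathcal G$ from the rounded market.

Run the mechanisms on the buyers' unrounded reports, and round each seller's report up to the support of her rounded cost. Thresholds lie in this support, so the mechanisms remain truthful. True costs are at most the rounded ones, so Lemma 2.3 holds with "$\ge$" in place of equality.

In Section 3 all finite prices are multiples of $\gamma$. Hence the active set is the same as in the rounded market, and each $g_e$ can only be larger. So Proposition 3.2 holds unchanged.

In Section 4, define $v$, $T$, $W_{-i}$ and $\mu_i$ from the true values. Define $y$, $\tau$, $\theta$, $O$ and $\mathrm{Light}$ from the rounded values. Inequality (5) and Lemma 4.3 then concern only the rounded market, and (7) still holds because true values are at least the rounded ones. The only change is that a light trade now satisfies $v_e\le\tau_i+\theta_k+\gamma$. This adds $\gamma m$ to the right side of (8). Hence one of the three mechanisms has
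$$L_\lambda\ge\frac{\mathrm{FB}}{558}-O\big((1+\lambda_0)\gamma m\big).$$
For small enough $\gamma$, both claims follow from Lemma 2.1. ∎
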